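# Stationary conjugation orbits and the classification of ergodic Gaussian automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** All ergodic Gaussian automorphisms are classified up to isomorphism, and it is determined when one is a factor of another. In zero entropy, factor maps correspond bijectively to stationary orbits of conjugation on linear isometries. Cesàro means of these orbits give a complete system of spectral invariants. Weakly isomorphic ergodic Gaussian automorphisms turn out to be isomorphic. Neither the spectral type nor the multiplicity of the first chaos is an invariant, even in zero entropy.

Bibliography: 16 titles. MSC 2020: 37A35, 37A30, 60G15.

Key words and phrases: Gaussian automorphism, isomorphism problem, singular spectrum, weakly homoclinic group, weak isomorphism.

## 1. Introduction

An automorphism $T$ of a standard probability space $(X,\mu)$ is identified with the operator $f\mapsto f\circ T$. Hilbert spaces are separable. Spectral measures live on $\mathbb T=\mathbb R/\mathbb Z$, and $e(t)=e^{2\pi it}$. Spectral notions for a real operator refer to its complexification.

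**Gaussian automorphisms.** Let $U$ be an orthogonal operator on a real Hilbert space $H$. Realize $H$ as a generating space of centered Gaussian variables in $L^2(X,\mu)$. Then $U$ extends to an automorphism $G(U)$, which is ergodic exactly when $U$ has continuous spectrum. If $U$ has maximal spectral type $\sigma$, then $G(U)$ has maximal spectral type
$$\exp\sigma=\sum_{k\ge0}\sigma^{*k}/k!.$$
For cyclic $U$ we obtain the shift $G_\sigma$ of the Gaussian process with spectral measure $\sigma$.

**The isomorphism problem.** When are $G(U)$ and $G(V)$ isomorphic? Split an operator with continuous spectrum into its singular and absolutely continuous parts, $U=U_s\oplus U_a$. It is known that $G(U_s)$ has zero entropy, and that $G(U_a)$ is Bernoulli of infinite entropy if $U_a\ne0$ [3], [4], [7]. So the problem concerns singular spectrum.

The earlier results known to us treat situations in which the first chaos $H$ is canonical. They come from the Foiaş–Strătilă theorem and its extensions [5], [8], and from the work of Thouvenot [6] and of Lemańczyk, Parreau and Thouvenot [7]. The last paper describes the factors and centralizer of Gaussian automorphisms whose ergodic self-joinings are Gaussian, including those with simple spectrum. In general the first chaos is not canonical, and the answer has a different form.

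**Conjugation and its Cesàro means.** Extending Gordin's homoclinic group, Ryzhikov [1] considered the operators $W$ for which
$$\frac1N\sum_{n=1}^N U^{-n}WU^n\to I.$$
He studied this conjugation in the orthogonal group and transferred the result to $G(U)$. The same conjugation appears here, with *stationary* orbits.

Let $V$ be an orthogonal operator on $K$. A **stationary field** over $T$ is a bounded measurable family of operators $W(x):K\to H$ such that
$$W(Tx)=U^{-1}W(x)V\quad\text{a.e.}$$
In zero entropy, stationary fields of isometries over $G(U)$ will produce all factor maps $G(U)\to G(V)$. The Cesàro means above will produce the invariants.

**Invariant weights.** Let $\sigma,\tau$ be symmetric measures of the maximal spectral types of $U_s,V_s$. Fix any symmetric continuous singular probability $\kappa\gg\sigma+\tau$. Let $m_U,m_V:\mathbb T\to\{0,1,\dots,\infty\}$ be the multiplicity functions of $U_s,V_s$, defined $\kappa$-a.e.

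For each $\theta$ there is a Borel set $D_\theta$ on which $\kappa$ and $\kappa(\cdot+\theta)$ are equivalent, and off which they are mutually singular. A *weight* is a measure $\nu=\varphi\kappa$ with $0\le\varphi\le\infty$; we put $0\cdot\infty=0$. Given a measure $\rho$, call a weight *$\rho$-invariant* if for $\rho$-a.e. $\theta$
$$\nu(A+\theta)=\nu(A)\quad\text{for all Borel }A\subset D_\theta .$$

**Theorem 1.** *Let $U,V$ have continuous spectrum.*

*(a) $G(V)$ is a factor of $G(U)$ if and only if $U_a=0$ implies $V_a=0$, and*
$$\int m_V\,d\nu\le\int m_U\,d\nu \tag{1}$$
*for every $\exp\sigma$-invariant weight $\nu$.*

*(b) $G(U)$ and $G(V)$ are isomorphic if and only if $U_a,V_a$ are both zero or both nonzero, $\exp\sigma\sim\exp\tau$, and equality holds in (1) for every $\exp\sigma$-invariant weight.*

**Corollary.** *Two ergodic Gaussian automorphisms are isomorphic if each is a factor of the other, or if their Cartesian squares are isomorphic.*

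The second assertion answers, within the Gaussian class, Thouvenot's question on Cartesian squares (see [9]). If $\kappa(D_\theta)=0$ for $\exp\sigma$-a.e. $\theta\ne0$, all weights are invariant and equality in (1) means $m_U=m_V$. The next statement shows that in general multiplicity is replaced by a continuous quantity.

**Theorem 2.** *There are pairwise non-isomorphic ergodic Gaussian automorphisms $T_c$, $0<c\le\infty$, of zero entropy, such that $T_b\times T_c\cong T_{b+c}$. For every $c$ there are mutually singular measures $\sigma,\tau$ with $G_\sigma\cong T_c\cong G_\tau$.*

The paper establishes:

(§2) an order on the frequencies of a singular measure, and a restriction on the correlations of Gaussian processes;

(§3) a criterion for the existence of stationary fields of isometries;

(§4) the description of all factor maps in zero entropy, and Theorem 1;

(§5) Theorem 2.

Questions are collected in §6. For Gaussian systems and Wiener chaos see [2], [10].

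## 2. The order of frequencies and correlations of Gaussian processes

For $t\in\operatorname{supp}\kappa$ put
$$\Delta_\theta(t)=\lim_{r\to0}\frac{\kappa[t+\theta-r,\,t+\theta+r]}{\kappa[t-r,\,t+r]}$$
when the limit exists. Write $t\prec t+\theta$ if it is zero, and $t\asymp t+\theta$ if it is finite and positive. Then $\asymp$ is a Borel equivalence relation on the support, and $\prec$ is a Borel strict partial order compatible with it.

By differentiation of measures, for each $\theta$ the limit exists and is finite $\kappa$-a.e., and we may take $D_\theta=\{t:t\asymp t+\theta\}$. The measure $\kappa(\cdot+\theta)$ equals $\Delta_\theta\kappa$ on $D_\theta$ and vanishes on $\{t:t\prec t+\theta\}$. In dimension one, the same derivative is obtained a.e. from one-sided arcs.

Define the **height** of a frequency $s$ by
$$h(s)=\kappa\{t:t\prec s\}.$$
This is an even Borel function, constant on $\asymp$-classes. For $(t_1,\dots,t_k)\in\mathbb T^k$ write $s=\sum t_a$, and put
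$$N_k=\{t_a\prec s\text{ for all }a\},\qquad L_{k,a}=\{t_a\asymp s\}.$$

**Lemma 1.** *The sets $N_k,L_{k,1},\dots,L_{k,k}$ partition $\mathbb T^k$ modulo $\kappa^k$. Almost everywhere on $L_{k,a}$,*
$$h(t_b)<h(t_a)=h(s)\qquad(b\ne a).$$

The disjointness assertion is a form of Host's theorem on measures [11]. We include a proof.

Proof. The sets cover almost everything by Fubini's theorem. Suppose that $L_{k,1}\cap L_{k,2}$ has positive measure. Almost everywhere on it, $\kappa[t_1,t_1+r]/\kappa[t_2,t_2+r]$ has a finite positive limit, since both terms can be compared with $\kappa[s,s+r]$.

Fix suitable $t_2,\dots,t_k$ and put $\phi(r)=\kappa[t_2,t_2+r]$. As $\kappa$ is singular, there are a compact Lebesgue-null set $E$ with $\kappa(E)>0$ and constants $C,r_0$ such that
$$C^{-1}\phi(r)\le\kappa[t,t+r]\le C\phi(r)\qquad(t\in E,\ r<r_0).$$
Thus a gap of $E$ of length $l<r_0$ has measure at least $\phi(l)/C$. Any arc of length $l$ meets $E$ in measure at most $C\phi(l)$.

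Remove finitely many gaps, including all those of length at least $r_0$. The length of each remaining arc is the sum of the lengths of the gaps inside it. Cut it into consecutive arcs of these lengths. This gives
$$\kappa(E)\le C^2\sum_{\text{remaining gaps }\Gamma}\kappa(\Gamma).$$
The right side can be made arbitrarily small, a contradiction.

Hence $t_b\prec t_a$ a.e. on $L_{k,a}$. It remains to see that $t\prec s$ implies $h(t)<h(s)$ for $\kappa^2$-a.e. pair. Otherwise, for some $s$, the set $A=\{t\prec s:h(t)=h(s)\}$ has positive measure. Each $t\in A$ has the same predecessors as $s$ modulo $\kappa$. So $t'\prec t$ for a.e. pair in $A\times A$, contradicting antisymmetry. ∎

Let $f_1,\dots,f_k\in L^2(X)$ be unit vectors generating independent factors of an automorphism $T$. Denote their spectral measures by $\alpha_a$, and put $\alpha=\alpha_1\times\dots\times\alpha_k$. There is an isometry
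$$J:L^2(\alpha)\to L^2(X),\qquad J(\psi_1\otimes\dots\otimes\psi_k)=\prod_a\psi_a(T)f_a .$$

**Lemma 2.** *Let $(T^ng)$ be a real centered Gaussian process with spectral measure $\gamma$. If $\gamma,\alpha_1,\dots,\alpha_k\ll\kappa$, then $\langle J1_{N_k},g\rangle=0$.*

The proof compares amounts of information at a fixed spectral resolution, in the spirit of rate–distortion estimates.

Proof. *An entropy inequality.* Let $y=(y_j)$ be a finite orthonormal family in the complexification of a real Gaussian space. For every discrete random variable $Q$,
$$\sum_j\|\mathbb E(y_j\mid Q)\|^2\le2\operatorname{Ent}(Q). \tag{2}$$
Indeed, let $A$ have probability $p>0$ and put $v=\mathbb E(y\mid A)$. The variable $\operatorname{Re}\sum\bar v_jy_j$ is centered Gaussian with variance at most $|v|^2$, and its mean on $A$ is $|v|^2$. Jensen's inequality gives $e^{|v|^2}\le p^{-1}e^{|v|^2/2}$, so $|v|^2\le2\log(1/p)$. Average this over the atoms of $Q$.

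*Good cubes.* Divide $\mathbb T$ into arcs $\Lambda_i=[i/n,(i+1)/n)$, $i\in\mathbb Z/n$, where $n\ge k$. Fix $\varepsilon>0$. Call the cube with index $\mathbf i=(i_1,\dots,i_k)$ good if
$$\gamma(\Lambda_{|\mathbf i|+d})\le\varepsilon\,\alpha_a(\Lambda_{i_a})\qquad(1\le a\le k,\ 0\le d<k), \tag{3}$$
where $|\mathbf i|=\sum i_a$. We claim that every union $F$ of good cubes satisfies
$$|\langle J1_F,g\rangle|\le k\sqrt{24k\,2^k\varepsilon}. \tag{4}$$

Put $g_j=1_{\Lambda_j}(T)g$ and $z_{a,i}=\alpha_a(\Lambda_i)^{-1/2}1_{\Lambda_i}(T)f_a$, omitting arcs of zero measure. Round each $z=z_{a,i}$ at random:
$$z'=\lfloor\operatorname{Re}z+u\rfloor+\mathrm i\lfloor\operatorname{Im}z+u'\rfloor .$$
Here $u,u'$ are fresh independent variables, uniform on $[0,1]$. The rounding is conditionally unbiased, and $\mathbb E|z'|^2\le3/2$. Consequently
$$\operatorname{Ent}(z')\le\mathbb E|z'|^2+\log\sum_{w\in\mathbb Z[\mathrm i]}e^{-|w|^2}<3 .$$
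For fixed $a$ the rounded variables remain orthogonal, and the families with different $a$ remain independent. Therefore the products
$$\xi_{\mathbf i}=\prod_a\alpha_a(\Lambda_{i_a})^{1/2}z'_{a,i_a}$$
are orthogonal, and $\sum\|\xi_{\mathbf i}\|^2\le2^k$. The unrounded product has spectrum in $\bigcup_{d<k}\Lambda_{|\mathbf i|+d}$. Hence
$$\langle J1_F,g\rangle=\sum_{d<k}\sum_j\langle\Xi_{d,j},g_j\rangle,$$
where $\Xi_{d,j}$ is the sum of $\xi_{\mathbf i}$ over the cubes of $F$ with $|\mathbf i|+d=j$.

Define $\ell(j)\in\mathbb Z$ by $2^{-\ell(j)-1}<\gamma(\Lambda_j)\le2^{-\ell(j)}$. Let $Q_\ell$ be the collection of those $z'_{a,i}$ for which $2^{-\ell}<2\varepsilon\alpha_a(\Lambda_i)$, and let $n_\ell$ be their number. By (3), $\Xi_{d,j}$ is $Q_{\ell(j)}$-measurable. By (2),
$$\sum_j\|\mathbb E(g_j\mid Q_{\ell(j)})\|^2\le6\sum_\ell2^{-\ell}n_\ell\le6\sum_{a,i}4\varepsilon\alpha_a(\Lambda_i)=24k\varepsilon .$$
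The Cauchy–Schwarz inequality, applied for each $d$, gives (4).

*Passage to the limit.* Fix $a$ and the coordinates $t_b$, $b\ne a$, with sum $\theta$. If $Z$ is a compact subset of the corresponding section of $N_k$, then $\gamma(Z+\theta)=0$. The arcs that meet $Z$ and violate (3) for this $a$ have total $\alpha_a$-measure at most
$$k\varepsilon^{-1}\gamma\big(Z+\theta+[-k/n,k/n]\big)\to0\qquad(n\to\infty).$$
By inner regularity and dominated convergence, the part of $N_k$ outside the good cubes has $\alpha$-measure tending to zero. So $N_k$ is a limit in measure of unions of good cubes, and (4) holds for $F=N_k$. Let $\varepsilon\to0$. ∎

## 3. Cesàro means of stationary fields and invariant weights

In this section $T$ is any ergodic automorphism. Let $\rho$ be a finite symmetric measure of its maximal spectral type on all of $L^2(X)$. A weight $\varphi\kappa$ is $\rho$-invariant precisely when
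$$\varphi(t+\theta)=\varphi(t)/\Delta_\theta(t) \tag{5}$$
holds $\rho\times\kappa$-a.e. on $D=\{(\theta,t):t\in D_\theta\}$.

Let $U_0$ be multiplication by $e(t)$ on the complex space $\mathcal H=L^2(\kappa;\ell^2)$. The stationary fields for the pair $U_0,U_0$ form a von Neumann algebra $\mathcal M$ on $L^2(X;\mathcal H)$, namely the commutant of $L^\infty(X)$ and $T\otimes U_0$. The constant fields form the subalgebra
$$\mathcal A=L^\infty(\kappa)\,\bar\otimes\, B(\ell^2).$$
By the mean ergodic theorem,
$$\frac1N\sum_{n=1}^NU_0^{-n}WU_0^n\ \to\ \mathsf EW:=\int W(x)\,d\mu(x) \tag{6}$$
strongly for $W\in\mathcal M$. Thus this mean, similar in form to the one in [1], is a faithful normal conditional expectation $\mathsf E:\mathcal M\to\mathcal A$. It also follows that the center of $\mathcal M$ lies in $\mathcal A$.

A *trace* will mean a normal trace on the positive cone, with values in $[0,\infty]$. It need not be faithful or semifinite. The traces on $\mathcal A$ are exactly
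$$\operatorname{tr}_\nu A=\int\operatorname{tr}A(t)\,d\nu(t),$$
where $\nu$ is a weight.

**Lemma 3.** *(a) For $W\in\mathcal M$ and $f\in\mathcal H$, the joint spectral measure of $Wf$ under $T\otimes I$ and $I\otimes U_0$ is concentrated on $D$.*

*(b) The traces on $\mathcal M$ are exactly the maps $\operatorname{tr}_\nu\circ\mathsf E$ with $\nu$ a $\rho$-invariant weight.*

Proof. *Kernels.* Taking matrix entries in $\ell^2$, consider first a stationary field $W$ on $L^2(\kappa)$. Represent $L^2(X)$ spectrally as a subspace of $L^2(\rho;\ell^2)$ containing $L^2(\rho)e_1$. Let $w(\theta,t)$ and $w'(\theta,s)$ represent $W1$ and the complex conjugate of $W^*1$. Stationarity gives
$$Wf=w(\theta,t)f(t+\theta),\qquad \overline{W^*f}=w'(\theta,s)\overline{f(s-\theta)}. \tag{7}$$
Apply the identity $\langle W(x)f,1\rangle=\langle f,W(x)^*1\rangle$ to all characters $f$. For $\rho$-a.e. $\theta$ we get an equality of vector measures,
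$$w(\theta,t)\,d\kappa(t)=w'(\theta,t+\theta)\,d\kappa(t+\theta).$$
Both sides are therefore concentrated on $D_\theta$, where
$$w(\theta,t)=\Delta_\theta(t)\,w'(\theta,t+\theta). \tag{8}$$
This proves (a).

Take norms in (7) and let $|f|^2$ increase to $\varphi$. For $\nu=\varphi\kappa$ we obtain
$$\begin{aligned}\int\mathsf E(W^*W)\,d\nu&=\iint_D|w|^2\varphi(t+\theta)\,d\kappa\,d\rho,\\ \int\mathsf E(WW^*)\,d\nu&=\iint_D|w|^2\frac{\varphi(t)}{\Delta_\theta(t)}\,d\kappa\,d\rho .\end{aligned} \tag{9}$$
Summing over matrix entries shows that $\operatorname{tr}_\nu\circ\mathsf E$ is a trace if (5) holds.

*Necessity of (5).* Suppose that $\operatorname{tr}_\nu\circ\mathsf E$ is a trace. Let $F\subset D$ be a Borel set on which $\Delta$ and $1/\Delta$ are bounded. Put $w=1_Fe_1$, and define $w'$ by (8), with value zero elsewhere. The right sides of (7) define bounded maps
$$R,R':L^2(\kappa)\to L^2(X;L^2(\kappa))$$
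such that $\langle(Rf)(x),f'\rangle=\langle f,(R'f')(x)\rangle$ a.e.

Extend these maps $L^\infty(X)$-linearly to the algebraic tensor product of $L^\infty(X)$ and $L^2(\kappa)$. Then $R'\subset R^*$, so $R$ is closable. Its closure $\bar R$ commutes with the unitaries of $L^\infty(X)$ and with $T\otimes U_0$. Hence the operators $W_n=\bar R\,1_{[0,n]}(|\bar R|)$ are stationary fields, and
$$\|W_nf\|\uparrow\|Rf\|,\qquad\|W_n^*f\|\uparrow\|R'f\|.$$
The trace identity for $W_n$ and monotone convergence show that the two right sides of (9) agree for $|w|^2=1_F$. Since $F$ is arbitrary, (5) follows.

*All traces have this form.* Let $\operatorname{Tr}$ be a trace on $\mathcal M$. There is a central projection $z$ such that $\operatorname{Tr}$ is semifinite on $\mathcal Mz$ and infinite on all nonzero positive elements of $\mathcal M(1-z)$. On the second part, $\operatorname{Tr}=\operatorname{Tr}\circ\mathsf E$ because $\mathsf E$ is faithful.

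On the first part, (6) and lower semicontinuity give $\operatorname{Tr}\mathsf EW\le\operatorname{Tr}W$ for $W\ge0$. So the restriction to $\mathcal Az$ is semifinite. Choose projections $p_n\uparrow z$ in $\mathcal A$ of finite trace. The normal functional $W\mapsto\operatorname{Tr}(p_nWp_n)$ is invariant under conjugation by $U_0$. By (6), it takes the same value at $W$ and at $\mathsf EW$. Letting $n\to\infty$ gives $\operatorname{Tr}=\operatorname{Tr}\circ\mathsf E$. ∎

We also need a standard consequence of comparison theory [12, Chapters 6 and 8].

*In a von Neumann algebra on a separable space, projections satisfy $p\precsim q$ if $\operatorname{Tr}p\le\operatorname{Tr}q$ for every trace. If equality always holds, then $p\sim q$.*

To recall the reason, traces with values $0,\infty$ compare the central supports. This settles the central part on which $q$ is properly infinite. On the part where $q$ is finite, failure of $p\precsim q$ would give a central $z$, below the central support of $q$, with $qz\sim p'<pz$. A faithful finite trace on the corner of $qz$ then extends to a trace violating the inequality. The last assertion is the Schröder–Bernstein theorem for projections.

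**Theorem 3.** *Let $U,V$ be orthogonal operators with spectral types absolutely continuous with respect to $\kappa$. A stationary field of isometries $K\to H$ over $T$ exists if and only if (1) holds for all $\rho$-invariant weights. If equality always holds, the isometries can be chosen onto.*

Proof. Identify $K_{\mathbb C},H_{\mathbb C}$ with the ranges of projections $p,q\in\mathcal A$, of ranks $m_V(t),m_U(t)$. A field of isometries gives $W\in\mathcal M$ with $W^*W=p$ and $WW^*\le q$. Lemma 3 yields (1).

For the converse we must respect the real structure. Call a set $A$ invariant if $1_A(t+\theta)=1_A(t)$ a.e. on $D$. Choose, modulo $\kappa$, a maximal invariant set $A_1$ disjoint from $-A_1$. Put $A_0=\mathbb T\setminus(A_1\cup-A_1)$.

If $\varphi$ satisfies (5), so does its reflection. The set $\{\varphi(t)>\varphi(-t)\}$ is then invariant and disjoint from its negative. By maximality, $\varphi$ is even on $A_0$.

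Put $A=A_1\cup(A_0\cap(0,\frac12))$. The sets $A,-A$ partition $\mathbb T$ modulo $\kappa$. For even $m\ge0$ and invariant $\nu$,
$$\int_Am\,d\nu=\int m\,\big(1_{A_1}+\tfrac121_{A_0}\big)\,d\nu,$$
and the weight on the right is again invariant. Thus (1), Lemma 3 and comparison give $1_Ap\precsim1_Aq$ in $\mathcal M$. In the case of equality, they give $1_Ap\sim1_Aq$.

Finally, $f\mapsto\sqrt2\,1_A(U)f$ is a real-linear isometry of $H$ onto $1_A(U)H_{\mathbb C}$ commuting with $U$. The same holds for $K$. So the partial isometry provided by comparison is the required real field. ∎

## 4. Factor maps and isomorphisms

Until the proof of Theorem 1, let $U,V$ have spectral types absolutely continuous with respect to $\kappa$. Let $T=G(U)$ act on $X$ and $S=G(V)$ act on $Y$.

**Height as time.** For Borel $B\subset\mathbb R$, let $P_B$ be the spectral projection of $\{t:h(t)\in B\}$, on $H$ or on $K$. It is real because $h$ is even. Write $P_a=P_{(-\infty,a]}$. The $\sigma$-algebra $\mathcal F_a$ generated by $P_aH$ is $T$-invariant.

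For the partition $-1=a_0<a_1<\dots$ of $[-1,1]$ with step $2^{-n}$, put
$$\mathcal P_n=\bigoplus_iL^2(\mathcal F_{a_{i-1}})\otimes P_{(a_{i-1},a_i]}H\ \subset\ L^2(X;H).$$
These spaces increase. Elements of the closure $\mathcal P$ of their union are called *predictable*. On each summand define $\mathcal I(\xi\otimes f)=\xi f$. By independence this extends to an isometry $\mathcal I:\mathcal P\to L^2(X)$, the Itô integral. It intertwines $T\otimes U$ and $T$.

Let $I_k:H^{\otimes k}\to L^2(X)$ be the Wick product map. The joint spectral measures on $H_{\mathbb C}^{\otimes k}$ are absolutely continuous with respect to $\kappa^k$. If $v\in H^{\otimes k}$ is spectrally supported on $L_{k,k}$, then
$$(I_{k-1}\otimes I)v\in\mathcal P,\qquad\mathcal I\big((I_{k-1}\otimes I)v\big)=I_kv. \tag{10}$$
Indeed, this is clear for tensors supported on $\{h\le a\}^{k-1}\times\{h>a\}$ with $a$ dyadic. By Lemma 1, these sets cover almost all of $L_{k,k}$.

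It is classical that predictable rotations preserve Wiener measure; see [13] for an abstract version. The point of the next theorem is that singular spectrum forces every factor map to have this form.

**Theorem 4.** *The formula*
$$g\circ\pi=\mathcal I(Wg),\qquad g\in K, \tag{11}$$
*gives a bijection between factor maps $\pi:G(U)\to G(V)$ and stationary fields of isometries $W(x):K\to H$ over $G(U)$.*

Proof. *From a field to a factor map.* First let $W$ be any stationary field. By Lemma 3(a), the component of $Wg$ in the tensor product of the $(k-1)$st chaos with $H$ is supported on $L_{k,k}$. By (10), $Wg$ is predictable. Since $h(t+\theta)=h(t)$ on $D$, we also have $P_BW=WP_B$.

Define
$$W^{(n)}=\sum_i\mathbb E(W\mid\mathcal F_{a_{i-1}})P_{(a_{i-1},a_i]}. \tag{12}$$
This field is stationary and block diagonal, and its norm is at most $\|W\|$. The vector $W^{(n)}g$ is the projection of $Wg$ onto $\mathcal P_n$. Hence $W^{(n)}\to W$ strongly on $L^2(X;K)$.

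Successive conditioning gives
$$\mathbb E\exp\Big(\mathrm i\,\mathcal I(W^{(n)}g)+\tfrac12\|W^{(n)}(x)g\|^2\Big)=1.$$
If the $W(x)$ are isometries, bounded convergence yields
$$\mathbb E\,e^{\mathrm i\mathcal I(Wg)}=e^{-\|g\|^2/2}.$$
So $g\mapsto\mathcal I(Wg)$ maps $K$ isometrically onto a Gaussian space and intertwines $V$ with $T$. This defines $\pi$.

*From a factor map to a field.* Use $\pi$ to regard $K$ as a Gaussian subspace of $L^2(X)$. Expand $g\in K$ as $\sum_{k\ge1}I_kg_k$, with $g_k$ symmetric.

Let $f_1,\dots,f_k\in H$ be unit vectors whose spectral measures are carried by disjoint symmetric sets. They generate independent factors, and
$$J1_{N_k}=I_k\big(1_{N_k}(f_1\otimes\dots\otimes f_k)\big).$$
Such tensors span a dense subspace, since $\kappa$ is continuous. Lemma 2 therefore gives $1_{N_k}g_k=0$.

By Lemma 1 and symmetry, $I_kg_k=I_k(k1_{L_{k,k}}g_k)$. The new tensor is real because $L_{k,k}=-L_{k,k}$. By (10), $g=\mathcal I(u_g)$ for a unique $u_g\in\mathcal P$. Moreover $h(t_k)=h(\sum t_a)$ on $L_{k,k}$, so
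$$\mathcal I(P_Bu_g)=P_Bg\in K. \tag{13}$$

We claim that $\|u_g(x)\|=\|g\|$ a.e. By (13), we can treat separately the atoms and the continuous part of the distribution of $h$ under $\kappa$.

Suppose $g=P_{\{a\}}g$. Then $u_g$ takes values in $P_{\{a\}}H$ and is measurable with respect to $P_{(-\infty,a)}H$. Conditionally on the latter space, $g$ is centered normal with variance $\|u_g(x)\|^2$. Since $g$ is itself Gaussian,
$$3\,\mathbb E\|u_g(x)\|^4=\mathbb Eg^4=3\big(\mathbb E\|u_g(x)\|^2\big)^2.$$
So the conditional variance is constant.

Suppose instead that $g$ belongs to the continuous part. For $f$ in the continuous part of $H$, the process $a\mapsto P_af$ is a Brownian motion with a continuous deterministic time change. Hence $\mathcal I(P_au_g)$ is a continuous martingale with bracket $\|P_au_g(x)\|^2$. This holds for simple integrands and passes to $L^2$ limits. By (13), the same martingale has independent Gaussian increments and continuous variance. Its total quadratic variation is therefore the constant $\|g\|^2$. The claim follows.

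The map $g\mapsto u_g$ is linear. Applying the claim on a countable dense rational subspace of $K$, we get isometries $W(x)$ with $u_g(x)=W(x)g$. Uniqueness of the integrand gives $(T\otimes U)u_g=u_{Vg}$, which is stationarity. ∎

**Composition.** Let $\pi:X\to Y$ have field $W$. For every predictable $v\in L^2(Y;K)$,
$$\mathcal I(v)\circ\pi=\mathcal I\big(W\cdot(v\circ\pi)\big). \tag{14}$$
It suffices to take $v=\xi\otimes g$, where $\xi$ is bounded and measurable with respect to $P_aK$, $a$ is dyadic, and $P_ag=0$. Then $\xi\circ\pi$ is $\mathcal F_a$-measurable by (13), and $P_aWg=0$. So $\xi\circ\pi$ can be moved inside the integral.

In particular, if $\pi':Y\to X$ has field $W'$, then $\pi'\pi$ has field $W(x)W'(\pi x)$.

**Lemma 4.** *Suppose that the field $W$ of a factor map $G(U)\to G(U)$ consists of orthogonal operators. Then the associated isometry of $L^2(X)$ is a strong limit of automorphisms commuting with $G(U)$.*

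Proof. Let $\Sigma(x)$ be the reflection equal to $-I$ on $\ker(W(x)+I)$ and to $I$ on its orthogonal complement. Put $A=\log(\Sigma W)$, using the principal branch. These are real stationary fields, $A$ is antisymmetric, and $W=\Sigma e^A$. In the notation of (12), put
$$W_n=\operatorname{sgn}(\Sigma^{(n)})\exp(A^{(n)}),\qquad\operatorname{sgn}0=1.$$
These are stationary orthogonal fields. They converge strongly to $W$, since $|\operatorname{sgn}y-y|\le1-y^2$ on $[-1,1]$.

The field $W_n$ preserves each block $P_{(a_{i-1},a_i]}H$ and is $\mathcal F_{a_{i-1}}$-measurable on it. If $(f_j)$ is an orthonormal basis of this block, then every $f$ in the block satisfies
$$f=\sum_j\langle f,W_n(x)f_j\rangle\,\mathcal I(W_nf_j).$$
By induction on $i$, the variables $\mathcal I(W_nf)$, $f\in H$, generate the whole $\sigma$-algebra. So $W_n$ defines an automorphism.

By (11), these automorphisms converge to the given isometry on $H$. They therefore converge on the functions $e^{\mathrm if}$, $f\in H$, which span a dense subspace of $L^2(X)$. ∎

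Proof of Theorem 1. By the facts recalled in §1, $G(U_s)$ is the Pinsker factor of $G(U)=G(U_s)\times G(U_a)$. A factor map onto $G(V)$ induces one from $G(U_s)$ onto $G(V_s)$. All nontrivial $G(U_a)$ are isomorphic and have infinite entropy. It therefore suffices to treat singular $U,V$.

Part (a) follows from Theorems 3 and 4 with $\rho=\exp\sigma$. Necessity in (b) follows from (a) and the invariance of the maximal spectral type.

Assume the conditions in (b). Theorem 3 gives fields of surjective isometries $K\to H$ over $T$ and $H\to K$ over $S$. Let
$$\iota:L^2(Y)\to L^2(X),\qquad\iota':L^2(X)\to L^2(Y)$$
be the corresponding embeddings. By (14) and Lemma 4, $\iota\iota'$ and $\iota'\iota$ lie in the strong closures of the centralizers $C(T)$ and $C(S)$.

We finish by Elliott's approximate intertwining argument [14]. Call an embedding admissible if it is obtained from $\iota$ or $\iota'$ by composing on both sides with elements of the centralizers. Let $j=\alpha\iota\beta$ be admissible, and let $F\subset L^2(Y)$ be finite. Choose $\eta\in C(S)$ close to $\iota'\iota$ on $\beta F$. Then
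$$j'=\beta^{-1}\eta^{-1}\iota'\alpha^{-1}$$
is admissible, and $j'j$ is as close to the identity on $F$ as we wish. The same holds with $X$ and $Y$ exchanged.

Inductively choose admissible $j_n,j_n'$ and increasing finite sets $F_n\subset L^2(Y)$, $F_n'\subset L^2(X)$ with dense unions. We require $j_nF_n\subset F_n'$, $j_n'F_n'\subset F_{n+1}$, and
$$\|j_n'j_nf-f\|<2^{-n}\ \ (f\in F_n),\qquad\|j_{n+1}j_n'f-f\|<2^{-n}\ \ (f\in F_n').$$
Then $\|j_{n+1}f-j_nf\|<2^{1-n}$ on $F_n$, and similarly for $j_n'$. The strong limits are mutually inverse isometries. They take indicators to indicators and intertwine $S$ with $T$, so they define an isomorphism. The theorem is proved. ∎

The corollary follows. Mutual factors have Pinsker factors of the same maximal spectral type and satisfy (1) in both directions. Passing to the Cartesian square doubles the multiplicity function and preserves $\sigma$.

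## 5. Continuous multiplicity

We use singular measures invariant under uncountable groups of translations. Measures of this kind are familiar from [15].

Proof of Theorem 2. For $n\ge1$ put
$$B_n=\bigcup_{k>n}\{j\in\mathbb N:\ k^3-k(k-n)<j\le k^3\}.$$
The blocks in this union are disjoint, and $B_{n+1}\subset B_n$. Let $\Omega_n\subset\mathbb T$ consist of the points with only finitely many nonzero binary digits outside $B_n$. Give it the measure $\lambda_n$ which is fair coin tossing on $B_n$ times counting measure on the remaining digit patterns.

Each $\lambda_n$ is infinite, $\sigma$-finite, continuous and singular. It is invariant under dyadic rational translations, and ergodic for them by the zero–one law. All the $\lambda_n$ and their reflections $\check\lambda_n$ are mutually singular. Let $\kappa$ be a symmetric probability equivalent to their sum.

A *cylinder* of $\Omega_n$ is obtained by prescribing an initial string of digits and requiring all later digits outside $B_n$ to vanish. Indicators of cylinders span a dense subspace of $L^1(\lambda_n)$.

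**Translations.** Every $\theta\in\Omega_{n+1}$ preserves $\lambda_n$. Indeed, for large $l$ it differs by a dyadic rational from a tail
$$\theta_l=\sum_{k\ge l}b_k2^{-k^3},\qquad0\le b_k<2^{k(k-n-1)}.$$
The $k$th block of a point of $\Omega_n$ is a uniform integer in $[0,2^{k(k-n)})$. Adding or subtracting $b_k$ takes it out of this range with probability at most $2^{-k}$. When this happens in no block, translation by $\pm\theta_l$ agrees with blockwise modular addition, which preserves $\lambda_n$. The Borel–Cantelli lemma proves the assertion.

The same estimate on cylinders shows that translation by $\theta_l$ tends strongly to the identity on $L^1(\lambda_n)$ as $l\to\infty$, uniformly over all such tails.

**The invariant weights.** The $\exp\kappa$-invariant weights are exactly
$$\nu=\sum_n(c_n\lambda_n+c_n'\check\lambda_n),\qquad c_n,c_n'\in[0,\infty]. \tag{15}$$
If $\nu$ is invariant, its density with respect to $\lambda_n$ has $\lambda_{n+1}$-a.e. $\theta$ as a period. Periods form a group, and $\lambda_{n+1}$ is invariant under dyadic rationals. So every dyadic rational is a period, and the density is constant. The same applies to $\check\lambda_n$.

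Conversely, $h$ is a.e. invariant under dyadic translations, so it equals a constant $h_n$ almost everywhere for $\lambda_n+\check\lambda_n$. Lemma 1, applied on $\Omega_{n+1}\times\Omega_n$, gives $h_{n+1}<h_n$.

Now take $\theta=t_1+\dots+t_k$ and $t\in D_\theta$, with the $t_b$ typical for $\kappa$ and $t$ typical for $\lambda_n+\check\lambda_n$. Lemma 1 gives $h(t_b)<h_n$, so all $t_b$ lie in $\pm\Omega_{n+1}$. Hence $\theta$ preserves $\lambda_n$ and $\check\lambda_n$. Thus every weight (15) satisfies (5).

**The examples.** Choose Borel sets $A_n\subset\Omega_n$ that meet every cylinder in positive measure. Let $\sigma$ be a symmetric probability equivalent to the sum of the measures $\lambda_n|_{A_n}$ and their reflections.

We check that $\kappa\ll\sigma*\sigma$. If $\lambda_n(F)>0$, ergodicity gives a dyadic $d$ with $\lambda_n((A_n+d)\cap F)>0$. By the uniform convergence above, this remains true with $d+\theta_l$ in place of $d$, for some large $l$ and all tails $\theta_l$. These points form a cylinder of $\Omega_{n+1}$, which meets $A_{n+1}$ in positive measure. Hence $\sigma*\sigma(F)>0$.

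Since also $\sigma\ll\kappa$, we have $\exp\sigma\sim\exp\kappa$. By Theorem 1 and (15), the sequence
$$\big(\lambda_n(A_n)\big)_{n\ge1}$$
is a complete invariant within this family of automorphisms $G_\sigma$. Under Cartesian products the multiplicity functions add, and so do these numbers.

Fix $0<c\le\infty$. There are countably many cylinders, and $\lambda_n$ is infinite and non-atomic. So we can choose disjoint sets $A_n,A_n'$ of measure $c$, each meeting every cylinder in positive measure. The two sequences give mutually singular spectral measures and isomorphic automorphisms. Take this automorphism as $T_c$. The theorem is proved. ∎

## 6. Concluding remarks and questions

1. The integrals $\int m_U\,d\nu$ play a role analogous to the Davis–Varaiya multiplicity of a filtration [16], here for $(\mathcal F_a)$ and with the dynamics taken into account. Can this filtration be recovered from the $P$-homoclinic groups of [1]?

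2. By (14), the field of an invertible factor map consists of surjective isometries. Lemma 4 shows that the fields of automorphisms are dense among stationary orthogonal fields. Which stationary orthogonal fields define automorphisms?

3. Lemma 1 uses the order structure of the line. Its analogue on $\mathbb T^2$ fails for Haar measure on a one-dimensional subtorus. What replaces Theorem 1 for Gaussian $\mathbb Z^d$-actions?
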